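\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Random complex zeroes:\\ the hole probability to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The probability that the Gaussian entire function
$\sum\zeta_k z^k/\sqrt{k!}$ does not vanish for $|z|\le r$ has a complete
asymptotic expansion as $r\to\infty$. The expansion comes from a closed
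formula whose relative error is $O(\exp(-r^c))$.
\end{abstract}

Let $\zeta_0,\zeta_1,\dots$ be independent complex random variables with
density $\pi^{-1}e^{-|w|^2}$, and let
\[
\psi(z)=\sum_{k\ge0}\zeta_k\frac{z^k}{\sqrt{k!}}\,,\qquad
p(r)=\PP\big(\psi\text{ has no zeroes in }\{|z|\le r\}\big).
\]
Sodin and Tsirelson \cite{ST} showed that $-\log p(r)$ is of order $r^4$.
Nishry \cite{Ni} found the constant, which is $e^2/4$. The sharpest
published estimate known to us is that of Ghosh and Nishry \cite{GN},
\[
\log p(r)=-\tfrac14e^2r^4+O(r^2\log^2r)\,;
\]
see \cite{Du} for its extension to other weights. Here we determine $p(r)$
itself, with a relative error smaller than any power of $1/r$.

Put
\[
x=r^2,\qquad w_k=\frac{k!}{x^k}\,,\qquad
\sigma_k=\frac1{w_0w_1\cdots w_{k-1}}\,,\qquad S=\sum_{k\ge1}\sigma_k\,.
\]
The largest term of $S$ is the quantity behind the estimates of \cite{Ni}.
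Let $\nu$ be the mean and $m_2,m_3,\dots$ the central moments of the
distribution $(\sigma_k/S)_{k\ge1}$, and let $q=x/\nu$. As $r\to\infty$,
$q$ tends to $1/e$ and each $m_j$ stays bounded.

\begin{theorem}\label{thm1}
For every $J\ge2$, as $r\to\infty$,
\[
p(r)=\frac qS\prod_{k\ge1}(1-q^k)^2\cdot
\bigg(1+\frac{2-q^{-2}}{\nu}+\sum_{j=2}^{J-1}\frac{A_j}{\nu^j}
+O(r^{-2J})\bigg).
\]
Here $A_j$ is a polynomial in $m_2,\dots,m_j$ whose coefficients are smooth
functions of $q\in[0.3,0.4]$.
\end{theorem}

A rule that produces all the $A_j$ is given in Section~\ref{s6}. In terms
of $r$ alone, the theorem reads as follows.

\begin{corollary}
Let $\ell=\log(2\pi r^2)$ and $v=er^2-\ell/2$. For every $J\ge1$,
\begin{multline*}
\log p(r)=-\frac{e^2}4r^4+\frac e2r^2\ell-\frac{\ell^2}8-\frac16\log r
+C_0-\log\sum_{k\in\mathbb Z}e^{-(k-v)^2/2}\\
+\sum_{j=1}^{J}\frac{B_j(\ell,v)}{r^{2j}}+O(r^{-2J-1}).
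\end{multline*}
Here $C_0=\zeta'(-1)-\frac{13}{12}+2\sum_{k\ge1}\log(1-e^{-k})$, with
Riemann's $\zeta$, and $B_j$ is a polynomial in $\ell$ whose coefficients
are smooth $1$-periodic functions of $v$.
\end{corollary}

The letters $c$ and $C$ stand for positive absolute constants that may
change from place to place, and $r$ is always assumed large.

Theorem~\ref{thm1} is deduced from a more precise formula. Let $n_0$ be the
least integer $k>x$ with $w_k\ge1$. For a small $\delta>0$ put
\begin{equation}\label{par}
L=\lfloor r^\delta\rfloor,\qquad M=L^3,\qquad n=n_0+L\,.
\end{equation}
Let $\xi_1,\xi_2,\dots$ be independent, with $\xi_l$ distributed as
$\sqrt l\,\zeta_0$, and set
\begin{equation}\label{h}
h(z)=\sum_{k\ge0}h_kz^k=\exp\sum_{l\ge1}\frac{\xi_l}l z^l .
\end{equation}
From the lower triangular matrix $H=(h_{j-k})_{0\le j,k<M}$ form
\[
K=H^*\diag(w_0,\dots,w_{M-1})H,\qquad
K'=H^*\diag(w_{n-1},\dots,w_{n-M})H .
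\]
Let $\lambda_0\ge\lambda_1\ge\dots$ be the eigenvalues of $K$, and let
$\mathcal G$ be the event that $|\xi_l|\le M^4$ for all $l<M$.

\begin{theorem}\label{thm2}
If $\delta$ is a small enough absolute constant, then
$p(r)=\big(1+O(e^{-cr^\delta})\big)I(r)$, where
\[
I(r)=\frac1{\sigma_n}\,\E\bigg[\frac{\lambda_0^{-n}}
{\det(1+K'/\lambda_0)\prod_{j\ge1}(1-\lambda_j/\lambda_0)}\,;\,
\mathcal G\bigg].
\]
\end{theorem}

We do not claim that the series in Theorem~\ref{thm1} converges, and we
have no exact formula for finite $r$. We also leave open whether a formula
of this type holds with relative error $e^{-cr^2}$.

Precise hole asymptotics are known for determinantal processes, such as the
Ginibre ensemble \cite{Fo,Ch} and the zeroes of $\sum\zeta_kz^k$ \cite{PV}.
There the hole probability is an explicit product. The zeroes of $\psi$ are
not determinantal. We show instead that $p(r)$ is governed by the first and
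last few coefficients of a uniformly distributed zero-free polynomial
(Sections~\ref{s1} and~\ref{s2}). These coefficients have the same moments
as a simple Gaussian model (Section~\ref{s3}), and this allows us to
compute in that model (Sections~\ref{s4} and~\ref{s5}).

\section{Zero-free polynomials}\label{s1}

We have $w_{k+1}/w_k=(k+1)/x$ and, by Stirling's formula,
$n_0=ex+O(\log x)$. Hence $w_k\le1$ for $k<n_0$, $1\le w_{n_0}\le3$, and
\begin{equation}\label{sig}
\sigma_k\le Ce^{-c(k-n_0)^2}\sigma_{n_0},\qquad
S\asymp\sigma_{n_0}=e^{O(x^2)},\qquad \nu=n_0+O(1).
\end{equation}

Call a function \emph{zero-free} if it has no zeroes in the closed unit
disc. For $P=\sum P_kz^k$ write
\[
\|P\|^2=\sum|P_k|^2,\quad Q(P)=\sum w_k|P_k|^2,\quad
b(P)=\log\max\big(\|P\|,|P_0|^{-1}\big)\ge0 .
\]
Let $f(z)=\psi(rz)$, and let $f^{[n]}$ be the sum of its first $n$ Taylor
terms. This polynomial has density $\pi^{-n}\sigma_n^{-1}e^{-Q}$. Let
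$\Omega$ and $\Omega_n$ be the events that $f$ and $f^{[n]}$ are zero-free,
and let $p_n=\PP(\Omega_n)$. Until Section~\ref{s4}, $n$ and $M$ are free
parameters.

Let $\phi(z)=\prod_{i=1}^{n-1}(1-z_iz)$ be uniformly distributed among the
zero-free polynomials of degree $<n$ with $\phi(0)=1$. This set has volume
$\pi^{n-1}/(n-1)!$, and the $z_i$ have joint density $\pi^{1-n}|\Delta|^2$
on $\D^{n-1}$, where $\Delta$ is the Vandermonde determinant. Let $t$ be
independent of $\phi$, with density $t^{n-1}e^{-t}/(n-1)!$. Substituting
$f^{[n]}=f_0\phi$, we get
\begin{equation}\label{exact}
\E\big[\Psi(f^{[n]});\Omega_n\big]
=\sigma_n^{-1}\,\E\big[\Psi(\sqrt t\,\phi)\,e^{-t(Q(\phi)-1)}\big]
\end{equation}
for every $\Psi\ge0$ with $\Psi(e^{i\theta}P)=\Psi(P)$. This is a form of
the classical joint density of the zeroes; compare \cite{GN}, and \cite{BA}
for Kac polynomials.

We use Schur functions $s_\alpha$, $s_{\alpha/\beta}$ as in \cite{Ma}. The
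content of a box, its column minus its row, is denoted $c(\square)$, and
$(n)_d=n(n+1)\cdots(n+d-1)$. The dual Cauchy identity gives
\begin{equation}\label{dual}
\prod_{a=1}^d\phi(u_a)=\sum_\kappa(-1)^{|\kappa|}s_\kappa(u)\,
s_{\kappa'}(z_1,\dots,z_{n-1}),
\end{equation}
where $\kappa$ has at most $d$ parts, all less than $n$. If $\omega\ge0$ is
bounded and $\omega_k=\int_0^1\rho^k\omega(\rho)\,d\rho$, then by
orthogonality of monomials
\begin{equation}\label{orth}
\E\Big[s_\alpha\overline{s_\beta}\prod_i\omega(|z_i|^2)\Big]
=\delta_{\alpha\beta}\,(n-1)!\prod_{i=1}^{n-1}\omega_{\alpha_i+n-1-i}\,.
\end{equation}

\begin{lemma}\label{lem1}
For $n=n_0+L\ge n_0$ and integers $1\le d<n_0$,
\[
\E\big[e^{2d\,b(f^{[n]})};\Omega_n\big]\le2\sigma_{n_0}^{-1}n^{2L+3d^2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{exact} to $\|P\|^{2d}$ and to $|P_0|^{-2d}$, and integrate in
$t$. Since $Q(\phi)\ge1$ and $\|\phi\|\ge1$, both results are at most
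$\sigma_n^{-1}n^{2d}\,\E[\|\phi\|^{2d}Q(\phi)^{-L}]$.

In the spirit of \cite{ZZ,GN}, we bound $Q$ below by a product over the
zeroes. Let $\rho_k=(k+1)/x$. By log-convexity, $w_j\ge w_k\rho_k^{j-k}$
for all $j$. Jensen's inequality and Jensen's formula on the circle
$|z|^2=\rho_k$ then give
\[
Q(\phi)\ge w_k\rho_k^{-k}\prod_i\max(1,\rho_k|z_i|^2).
\]
From now on $k$ runs over $n_0\le k<n$. Multiplying these inequalities, we get
\[
\sigma_n^{-1}Q(\phi)^{-L}\le\sigma_{n_0}^{-1}\prod_k\rho_k^k\,
\prod_i\omega(|z_i|^2),\qquad\omega(\rho)=\prod_k\max(1,\rho_k\rho)^{-1}.
\]

Now $\|\phi\|^{2d}$ is at most the mean of $|\phi|^{2d}$ over the unit
circle $\T$, and the moments $\omega_j$ decrease. Also
$\sum_\kappa s_\kappa(1,\dots,1)^2\le n^{d^2}$, since the sum counts pairs
of Gelfand--Tsetlin patterns with a common top row. So \eqref{dual} and
\eqref{orth} give
\[
\E\Big[\|\phi\|^{2d}\prod_i\omega(|z_i|^2)\Big]
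\le n^{d^2}\prod_{i=1}^{n-1}i\,\omega_{i-1}.
\]
Keeping in $\omega$ only the factors with $k>n-i$, we find
\[
i\,\omega_{i-1}\le\frac i{i-\min(i-1,L)}\prod_{k>n-i}\rho_k^{-1}.
\]
Each $\rho_k$ occurs here for $k-1$ values of $i$. The product of the
fractions is at most $n^L$, and so is $\prod_k\rho_k$. The lemma follows.
\end{proof}

\section{Removal of the tail}\label{s2}

\begin{lemma}\label{lem2}
If $\log^6x\le L\le x$ and $n=n_0+L$, then
\[
|p(r)-p_n|\le e^{-cL}(p_n+1/S).
\]
\end{lemma}

A zero-free function can be far smaller on $\T$ than its tail, so
Rouch\'e's theorem does not apply directly. We get around this by moving
the polynomial slightly when the tail is attached.

\begin{claim}\label{cl1}
There is an absolute constant $a$ such that, for $\log^5x\le Y\le2x^3$,
$n=n_0+\lceil aY\rceil$ and any $Y'$,
\begin{align}
\PP\big(\Omega,\ Y'\le b(f)\le Y\big)&\le
(1+e^{-Y})\,\PP\big(\Omega_n,\ b(f^{[n]})\ge Y'-1\big)+e^{-x^3},\label{up}\\
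\PP\big(\Omega_n,\ b(f^{[n]})\le Y\big)&\le(1+e^{-Y})\,p(r)+e^{-x^3}.
\label{down}
\end{align}
\end{claim}

\begin{proof}[Proof of the claim]
Put $L=n-n_0$, and note that any fixed power of $n$ is less than $e^Y$.
Outside an event of probability at most $e^{-x^3}$, we have
$|\zeta_k|\le(k+x)^2$ for all $k$. Then $Q(f^{[n]})\le n^6$, and the tail
$T=f-f^{[n]}$ satisfies $|T_k|\le(k+x)^2\,0.61^{k-n_0}$. Fix such a tail.

For $j=1,2$ let $\mathcal U_j$ be the open set of polynomials $P$ of degree
$<n$ such that $\|P\|<e^{60jY}$ and $|P(z)|>e^{-60jY}$ for $|z|\le0.9$. For
$P\in\mathcal U_2$ write $1/P=\sum\gamma_jz^j$, so that
$|\gamma_j|\le e^{120Y}0.9^{-j}$. Define two functions on $\T$, with
subscripts denoting Fourier coefficients:
\[
B=\sum_{k\ge n_0}z^k\sum_{j\ge0}T_{k+j}\overline{\gamma_j}\,,\qquad
A=-\sum_{k<0}z^k\sum_{j\ge0}(B\overline P)_{k-j}\gamma_j\,.
\]
We have $(B\overline P)_k=0$ for $k\le-L$, so $A$ involves only the
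$\gamma_j$ with $j<L$. By construction, $(B\overline P)_k=T_k$ for
$k\ge n_0$, and $AP+B\overline P$ has no negative frequencies. Therefore
\begin{equation}\label{Gamma}
P+AP+B\overline P=\Gamma(P)+T\quad\text{on }\T,
\end{equation}
where $\Gamma(P)$ is a polynomial of degree $<n$.

The $\ell^1$-norms of the coefficients satisfy
\[
\|B\|_1\le e^{CY}(0.61/0.9)^L,\qquad \|A\|_1\le e^{CY}(0.61/0.81)^L .
\]
The same bounds hold for the derivatives of $A$ and $B$ in $P$, because the
derivative of $1/P$ in the direction $\dot P$ is $-\dot P/P^2$. Hence, for
$a$ large enough, each of $\|T\|_1$, $\|A\|_1$, $\|B\|_1$,
$\|\Gamma(P)-P\|$ and $\|d\Gamma-1\|$ is at most $\eta=e^{-L/4}$ on
$\mathcal U_2$, and $\eta\le e^{-200Y}$. This has three consequences.

(i) By \eqref{Gamma}, $|\Gamma(P)+T-P|\le2\eta|P|$ on $\T$. By Rouch\'e's
theorem, $P$ is zero-free if and only if $\Gamma(P)+T$ is.

(ii) The closed ball of radius $2\eta$ about any point of $\mathcal U_1$
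lies in $\mathcal U_2$. So $\Gamma$ is injective on $\mathcal U_1$, and
$\Gamma(\mathcal U_2)\supset\mathcal U_1$ by the contraction principle. The
Jacobian of $\Gamma$ is $1+O(n\eta)$.

(iii) We have $Q(\Gamma(P)-P)^{1/2}\le\eta+\eta\,Q(P)^{1/2}$. Indeed,
$w_k\le1$ for $k<n_0$, while for $n_0\le k<n$ we have
$\Gamma(P)_k-P_k=\sum_{j\ge1}A_{-j}P_{k+j}$ and $w_k\le w_{k+j}$. So if one
of $Q(P)$, $Q(\Gamma(P))$ is at most $n^6$, they differ by $O(n^6\eta)$.

Finally, let $F$ be zero-free with $b(F)\le Y$. The mean of $\log^-|F|$
over $\T$ equals the mean of $\log^+|F|$ minus $\log|F_0|$, which is at
most $3Y$. By the Poisson formula, $|F(z)|\ge e^{-57Y}$ for $|z|\le0.9$.
Thus $f^{[n]}\in\mathcal U_1$ on the events on the left of \eqref{up} and
\eqref{down}.

For \eqref{down}, apply $\Gamma$ to the set of these $f^{[n]}$. For
\eqref{up}, take the preimage of this set, and note that $\Gamma(P)+T=f$
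implies $\|P-f\|\le2\eta$, hence $|b(P)-b(f)|\le1$. By (i)--(iii), both
inequalities follow on changing variables and integrating over $T$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
For $Y$ and $n$ as in the claim, Lemma~\ref{lem1} with
$d=\lfloor\log^2x\rfloor$ and Markov's inequality give
\begin{equation}\label{tailb}
\PP\big(\Omega_n,\ b(f^{[n]})\ge Y/2-1\big)\le e^{-Y}/S .
\end{equation}
Take $Y=L/a$. Then \eqref{down} and \eqref{tailb} give the lower bound for
$p(r)$.

For the upper bound, split $\Omega$ according to the value of $b(f)$. By
\eqref{up}, the part where $b(f)\le Y$ has probability at most
$(1+e^{-Y})p_n+e^{-x^3}$. If $j\ge1$ and $2^jY\le2x^3$, apply \eqref{up}
and \eqref{tailb} with $2^jY$ in place of $Y$. They show that the part
where $2^{j-1}Y\le b(f)\le2^jY$ has probability at most
$2e^{-2^jY}/S+e^{-x^3}$. Lastly, $\PP(b(f)>x^3)\le e^{-x^3}$, since
$\E\|f\|^2=e^x$ and $f_0=\zeta_0$. Add these bounds and use
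$S=e^{O(x^2)}$.
\end{proof}

\section{Moments of the first and last coefficients}\label{s3}

Write $F^\#$ for the series whose coefficients are conjugate to those of
$F$, and let $\phi^*(z)=z^{n-1}\phi^\#(1/z)$. Fix $M$ and let $n\ge2M$. Let
$g$ be a standard complex Gaussian vector in $\C^n$, independent of $h$,
and put
\[
G=\sum_{0\le k<M}g_{k+1}z^k,\qquad G'=\sum_{1\le k<M}g_{M+k}z^k .
\]
We compare two random vectors, in which all series are taken modulo $z^M$:
\begin{align*}
X&=\big(t/n;\ \phi,\ \phi^\#;\ \sqrt t\,\phi^*,\ \sqrt t\,\phi^{*\#}\big),\\
X'&=\Big(\frac{\|g\|^2}n;\ h\cdot\Big(1+\frac{iG'}{\|g\|}\Big),\
h^\#\cdot\Big(1+\frac{iG'^\#}{\|g\|}\Big);\ hG,\ h^\#G^\#\Big).
\end{align*}
Note that the second and third entries of $X'$ are not conjugate. A general
point of the ambient complex space is written
$(\tau;\phi,\tilde\phi;F,\tilde F)$, with $\phi_0=\tilde\phi_0=1$. Call a
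function on this space \emph{balanced} if it is invariant under
$(F,\tilde F)\mapsto(\theta F,\tilde F/\theta)$ for all $\theta\ne0$.

\begin{lemma}\label{lem3}
If $\Psi$ is a balanced polynomial, then $\E\Psi(X)=\E\Psi(X')$ for all
sufficiently large $n$.
\end{lemma}

We need two known identities in the variables $u_1,\dots,u_d$ and
$v_1,\dots,v_d$. Let $\Pi(u,v)=\prod_{a,b}(1-u_av_b)^{-1}$, and let
$\mathcal P_k(u,v)$ be the sum of the permanents of all $k\times k$
submatrices of $\big(u_av_b/(1-u_av_b)\big)$, with $\mathcal P_0=1$. Then
\begin{gather}
\det\big[(1-u_av_b)^{-2}\big]=\Delta(u)\Delta(v)\,\Pi(u,v)\,
\per\big[(1-u_av_b)^{-1}\big],\label{Bor}\\
\sum_\kappa s_\kappa(u)s_\kappa(v)\prod_{j=1}^d
\frac{n+j-1-\kappa_j}{n+j-1}
=\Pi(u,v)\sum_{k=0}^d\frac{(-1)^k}{(n)_k}\,\mathcal P_k(u,v).\label{NS}
\end{gather}
The first is Borchardt's identity, which is also a key tool in \cite{PV}.
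The second, in which $\kappa$ runs over all partitions, is the Schur case
of the main theorem of Nazarov and Sklyanin \cite{NS}. The use of
\eqref{dual} to compute moments follows Bump and Gamburd \cite{BG}.

\begin{proof}[Proof of Lemma \ref{lem3}]
The variable $\|g\|^2$ is distributed as $t$ and is independent of
$g/\|g\|$. So it suffices to compare each fixed coefficient, of degree $<M$
in every variable, of
\begin{equation}\label{mom}
\E\prod_{a=1}^d\phi(u_a)\phi^\#(v_a)
\prod_{b=1}^{d'}\phi^{*\#}(u'_b)\phi^*(v'_b)
\end{equation}
and of its analogue for $X'$, in which $\phi^*$ becomes $hG/\|g\|$. A
monomial of bidegree $(m,m)$ in $g/\|g\|$ has the Gaussian expectation
divided by $(n)_m$. By Wick's formula the analogue is therefore
\begin{equation}\label{target}
\Pi(u,v)\Pi(u',v')\Pi(u,u')\Pi(v,v')\,
\per\Big[\frac1{1-u'_av'_b}\Big]
\sum_k\frac{(-1)^k\,\mathcal P_k(u,v)}{(n)_{d'+k}}\,.
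\end{equation}

By \eqref{orth}, telescoping along the columns and then along the rows of
$\kappa$,
\[
\E|s_{\kappa'}|^2=\prod_i\frac{n-i}{n-i+\kappa'_i}
=\prod_{\square\in\kappa}\frac{n-1-c(\square)}{n-c(\square)}
=\prod_j\frac{n+j-1-\kappa_j}{n+j-1}\,.
\]
Hence \eqref{dual} and the Cauchy--Binet formula give, with $l=n+d-1$,
\begin{equation}\label{det}
\E\prod_{a=1}^d\phi(u_a)\phi^\#(v_a)=
\frac{\det\big[\sum_{m=0}^{l-1}(l-m)(u_av_b)^m\big]}
{(n)_d\,\Delta(u)\Delta(v)}\,.
\end{equation}
Apply this to the $d+d'$ variables $(u,1/u')$ and $(v,1/v')$, so that now
$l=n+d+d'-1$. We find that \eqref{mom} equals
\[
\frac{\Pi(u,u')\Pi(v,v')}
{(n)_{d+d'}\,\Delta(u)\Delta(v)\Delta(u')\Delta(v')}
\]
times the determinant of a block matrix. Its diagonal blocks are
\[
\Big[\sum_{m<l}(l-m)(u_av_b)^m\Big],\qquad
\Big[\sum_{m<l}(m+1)(u'_av'_b)^m\Big],
\]
and its other entries are homogeneous of degree $l-1$.

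When $n$ is large, a fixed coefficient of \eqref{mom} does not change if we
delete these other entries and extend both sums to infinity. The second
block is then evaluated by \eqref{Bor}. The first is evaluated by
Cauchy--Binet and \eqref{NS}, with $n+d'$ in place of $n$. Since
$(n)_{d'}(n+d')_k=(n)_{d'+k}$, the result is \eqref{target}.
\end{proof}

\section{Passage to the Gaussian model}\label{s4}

From now on $L,M,n$ are given by \eqref{par}. Put $N=M^2$, $R=M^4$ and
$\ve=n^{-1/2}$. We take $\delta$ so small that $\ve R^C\to0$ for each of
the finitely many absolute constants $C$ below. Consider the balanced
function
\[
\Phi=\exp\Big(-\tau\sum_{1\le k<M}nw_k\,\phi_k\tilde\phi_k
-\sum_{0\le k<M}w_{n-1-k}F_k\tilde F_k\Big).
\]
For $M\le k<n-M$ we have $w_k\le e^{-cM}$, and $\E\,t|\phi_k|^2=n-k$ by
\eqref{det}. So \eqref{exact} gives
\begin{equation}\label{pnPhi}
\sigma_np_n=\E\Phi(X)+O(e^{-cM}).
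\end{equation}

Let $K_0=K-\diag(1,0,\dots,0)$, a positive semidefinite matrix. On
$\mathcal G$ we have $|h_k|\le R^k$ for $k<M$, and hence
$\tr K_0\le CR^2/x$. Moreover,
\begin{equation}\label{PhiX}
\Phi(X')=\exp\big(-\tilde v^{\sf T}K_0v-\langle K'G,G\rangle\big),
\end{equation}
where $v=(\|g\|,iG'_1,\dots,iG'_{M-1})$ and
$\tilde v=(\|g\|,i\overline{G'_1},\dots,i\overline{G'_{M-1}})$. The terms
of $\tilde v^{\sf T}K_0v$ that are linear in $\|g\|$ have a purely
imaginary sum. So $|\Phi(X')|\le\exp(\|K_0\|\|G'\|^2)$, and
\begin{equation}\label{L2}
\E\big(|\Phi(X')|^2\,\big|\,\xi\big)\le2\quad\text{on }\mathcal G .
\end{equation}

\begin{lemma}\label{lem4}
$\E\Phi(X)=\E[\Phi(X');\mathcal G]+O(e^{-M})$.
\end{lemma}

We expand both sides in Edgeworth series and identify the coefficients by
Lemma~\ref{lem3}. To this end we write each of $X$, $X'$ as a function
$X(\ve,\xi,y)$. Here $y\in\R^D$, $D\le4M$, is a random vector whose
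characteristic function given $\xi$ is, for small $\ve s$,
\begin{equation}\label{char}
\widehat\mu(s)=\exp\Big(-\tfrac12\|s\|^2+\sum_{j\ge1}\ve^jV_j(\xi,s)\Big).
\end{equation}

\emph{The vector $X'$.} Let $y$ consist of
$y_0=\ve(\sum_{k\ge2M}|g_k|^2-n)$ and of $\sqrt2\re g_k$, $\sqrt2\im g_k$
for $k<2M$. Then $\tau=1+\ve y_0+\ve^2\sum_{k<2M}|g_k|^2$,
$1/\|g\|=\ve\tau^{-1/2}$, and
\[
V_j=\frac{(is_0)^{j+2}}{j+2}-(2M-1)\frac{(is_0)^j}j\,.
\]

\emph{The vector $X$.} Let $U$ be a Haar unitary matrix of size $n$, with
eigenvalues $u_j$. In this case we put $\xi_l=-\tr U^l$, so that
$h(z)=\det(1-zU)$. We use three known facts.
\begin{itemize}
\item The eigenvalues of the $(n-1)\times(n-1)$ corner of $U$ have density
$\pi^{1-n}|\Delta|^2$ on $\D^{n-1}$ \cite{ZS}.
\item Any fixed joint moment of the $\xi_l,\bar\xi_l$ equals that of the
Gaussian variables in \eqref{h} once $n$ is large \cite{DS}.
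\item For large $n$, the law of $(\xi_l)_{l\le n^{1/3}}$ is within
$e^{-\sqrt n}$ of the Gaussian law in total variation
\cite[Proposition~1.2]{JL}.
\end{itemize}
The squared moduli of the last coordinates of the eigenvectors of $U$ are
uniform on the simplex and independent of the $u_j$. By the first fact and
Cramer's rule, we may therefore take
\[
t=\sum_{j=1}^nE_j,\qquad
\phi(z)=\frac{h(z)}t\sum_{j=1}^n\frac{E_j}{1-zu_j}\,,
\]
where the $E_j$ are independent standard exponential variables, independent
of $U$. In this case put $G(z)=\ve\sum_jE_ju_j/(1-zu_j)$. Let $y$ consist
of $y_0=\ve(t-n)$ and of $\sqrt2\re G_k$, $\sqrt2\im G_k$ for $0\le k<M$.
Then $\tau=1+\ve y_0$, and $\sqrt t\,\phi^*$ is a unimodular multiple of
$\tau^{-1/2}hG$. Inside balanced functions we may thus use
\[
X(\ve,\xi,y)=\big(\tau;\ h\cdot(1+\ve zG/\tau),\
h^\#\cdot(1+\ve zG^\#/\tau);\ hG/\tau,\ h^\#G^\#\big).
\]
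We have $s\cdot y=\ve\sum_jE_j\chi_s(u_j)-s_0/\ve$, where $\chi_s$ is a
real trigonometric polynomial of degree at most $M$, with mean $s_0$ and
$L^2$-norm $\|s\|$. So
$\widehat\mu(s)=e^{-is_0/\ve}\prod_j(1-i\ve\chi_s(u_j))^{-1}$, which is
\eqref{char} with
\[
V_j=\frac{i^{j+2}}{j+2}(\chi_s^{j+2})_0-\frac{i^j}j\sum_{l=1}^{jM}
\big((\chi_s^j)_l\,\xi_l+(\chi_s^j)_{-l}\,\bar\xi_l\big).
\]

In both cases $V_j$ is a polynomial that does not depend on $n$ and
vanishes to order at least $j$ at $s=0$, and
\begin{equation}\label{X0}
X(0,\xi,y)=(1;\ h,\ h^\#;\ hG,\ h^\#G^\#).
\end{equation}
Let $\Psi$ be a balanced polynomial, or let $\Psi=\Phi$ with the numbers
$nw_k$ and $w_{n-1-k}$ treated as constants. Let $W_j(\xi,y,s)$ be the
coefficient of $\ve^j$ in $\Psi(X(\ve,\xi,y))\exp(\sum_i\ve^iV_i)$. It is a
polynomial in $s$. Put
\[
\mathcal E_j(\Psi)=\E\,W_j(\xi,y,s-iy),
\]
where now $\xi$ is Gaussian as in \eqref{h}, $y$ and $s$ are standard
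Gaussian vectors in $\R^D$, and all three are independent. We write
$\mathcal E_j$ for the functional built from $X$ and $\mathcal E'_j$ for
the one built from $X'$. Lemma~\ref{lem4} follows at once from two claims.

\begin{claim}\label{cl2}
$\E\Phi(X)=\sum_{j<N}\mathcal E_j(\Phi)\ve^j+O(e^{-M})$. The same holds for
$\E[\Phi(X');\mathcal G]$, with $\mathcal E'_j$ in place of $\mathcal E_j$.
\end{claim}

\begin{claim}\label{cl3}
$\mathcal E_j(\Phi)=\mathcal E'_j(\Phi)$ for every $j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl2}]
We treat the two cases together. Let $|\cdot|$ denote the maximum norm,
taken for $\xi$ over $l\le M^3$. We begin with three estimates, in which
$\varrho\ge M$.

(a) If $j<N$ and $|\xi|,|s|\le\varrho$, with $s$ possibly complex, then
$|V_j|\le\varrho^{Cj}$. If $|s|\le R$, then
$\sum_{j\ge N}\ve^j|V_j|\le e^{-N}$. Both bounds follow from the formulas
for $V_j$; for the second we use $|\tr U^l|\le n$.

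(b) If $|\xi|\le R$, then $\PP(|y|>R\mid\xi)\le e^{-N}$ and
$\int_{|s|>R}|\widehat\mu|\,ds\le e^{-N}$. The first bound is Bernstein's
inequality. For the second we show that
\begin{equation}\label{decay}
|\widehat\mu(s)|\le(1+D\|s\|^2/n)^{-n/(4D)}.
\end{equation}
For $X'$ this follows from $|\widehat\mu(s)|\le(1+\|s\|^2/n)^{-n/4}$. For
$X$, each of the numbers $\ve^2\chi_s(u_j)^2$ is at most $D\|s\|^2/n$, and
their sum is at least $(1-4MR/n)\|s\|^2\ge\|s\|^2/2$. So \eqref{decay}
follows from the concavity of the logarithm. The square root of the right
side of \eqref{decay} is at most $e^{-cR^2}$ for $|s|>R$, and its integral
is at most $(CD)^D$. This gives the second bound.

(c) If $y$ is real and $|y|\le\varrho$, then $\Phi(X(\ve,\xi,y))$ is
holomorphic in $\ve$ and bounded by $e$ in the complex disc
$|\ve|\le\varrho^{-C}$. Indeed, in this disc $|\tau-1|\le0.01$, and the
coefficients of $\phi/h-1$ and of $\tilde\phi/h^\#-1$ have $\ell^1$-norm at
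most $0.01$. The second sum in $\Phi$ then has nonnegative real part. For
the first sum, put $\|P\|_*^2=\sum_{1\le k<M}nw_k|P_k|^2$. The weights
$nw_k$ decrease and are less than $4$, so $\|z^kh\|_*\le\|h\|_*+2$. Thus
$\|\phi-h\|_*$ and $\|\tilde\phi-h^\#\|_*$ are at most $0.01(\|h\|_*+2)$,
and
\[
\re\Big(\tau\sum nw_k\phi_k\tilde\phi_k\Big)
\ge\|h\|_*^2-0.04\,(\|h\|_*+2)^2\ge-1 .
\]

By the total variation bound, (b), \eqref{L2} and $|\Phi(X)|\le1$, we may
restrict the expectation to $|\xi|,|y|\le R$. Write the conditional density
of $y$ by Fourier inversion. By (b) we may restrict to $|s|\le R$, and by
(a) we may drop the $V_j$ with $j\ge N$. Since
$(2R)^{2D}=e^{O(M\log M)}$, we obtain, up to $O(e^{-N/3})$,
\[
\E\bigg[\iint_{|y|,|s|\le R}e^{-is\cdot y-\|s\|^2/2}
\Big\{\Phi(X(\ve,\xi,y))\,e^{\sum_{j<N}\ve^jV_j}\Big\}
\frac{ds\,dy}{(2\pi)^D}\,;\ |\xi|\le R\bigg].
\]
With the same accuracy we may take $\xi$ Gaussian here.

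By (a) and (c), the expression in braces is holomorphic and bounded by $C$
for $|\ve|\le\varrho^{-C}$, provided that $|\xi|,|y|,|s|\le\varrho$.
Cauchy's inequalities give $|W_j|\le C\varrho^{Cj}$ for $j<N$, also for
complex $s$. With $\varrho=R$ they allow us to replace the braces by
$\sum_{j<N}\ve^jW_j+O(e^{-N})$.

Next we remove the restriction on $s$. After a shift of the contour, the
$s$-integral of the $j$-th term is the standard Gaussian density at $y$
times $\E_sW_j(\xi,y,s-iy)$. Then we remove the restrictions on $y$ and
$\xi$. Each removal costs $O(e^{-N})$, because the growth $\varrho^{CN}$ is
beaten by the Gaussian tails $e^{-c\varrho^2/M^3}$ for $\varrho\ge R$. What
remains is $\sum_{j<N}\mathcal E_j(\Phi)\ve^j$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl3}]
The functionals depend on $M$ but not on $n$, so in this proof we may fix
$M$ and let $n$ vary. First let $\Psi$ be a balanced polynomial divisible
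by $\tau^m$, where $m$ is at least its degree in the other variables. Then
$\Psi(X(\ve,\xi,y))$ is a polynomial in $\ve,\xi,\bar\xi,y$. For $X'$ this
is true after deleting the terms that are odd in $G'$, which contribute
neither to $\E\Psi(X')$ nor to $\mathcal E'_j(\Psi)$. Compute the
conditional moments of $y$ by differentiating \eqref{char} at $s=0$, and
average over $\xi$ using \cite{DS}. For large $n$ this gives the finite
sums
\[
\E\Psi(X)=\sum_j\mathcal E_j(\Psi)\,n^{-j/2},\qquad
\E\Psi(X')=\sum_j\mathcal E'_j(\Psi)\,n^{-j/2}.
\]
By Lemma~\ref{lem3}, $\mathcal E_j(\Psi)=\mathcal E'_j(\Psi)$ for these
$\Psi$.

For a general $\Psi$ put
$\hat\Psi(\tau,\xi,G)=\Psi(\tau;h,h^\#;hG,h^\#G^\#)$, where
$\xi=(\xi_l)_{l<M}$. The map $(\xi,G)\mapsto(h,hG)\bmod z^M$ is a
polynomial bijection with a polynomial inverse. So the derivatives of
$\Psi$ at the point \eqref{X0} are combinations of derivatives of
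$\hat\Psi$ with polynomial coefficients. Apply the chain rule to $W_j$,
integrate by parts in $(\xi,G)$, and average over the remaining Gaussian
variables. We get
\[
\mathcal E_j(\Psi)-\mathcal E'_j(\Psi)=\sum_{a=0}^j
\E\big[Q_a\,\partial_\tau^a\hat\Psi(1,\xi,G)\big],
\]
where the $Q_a$ are polynomials in $\xi,\bar\xi,G,\bar G$ that do not
depend on $\Psi$. This is also valid for $\Psi=\Phi$, since all derivatives
of $\hat\Phi$ at $\tau=1$ grow at most polynomially.

Our functions $\Psi$ are balanced, so by averaging we may assume that each
$Q_a$ is invariant under $G\mapsto e^{i\theta}G$. Now take
$\hat\Psi=\pi(\tau)\overline{Q_a}$, where the polynomial $\pi$ is divisible
by a high power of $\tau$ and satisfies $\pi^{(b)}(1)=\delta_{ab}$ for
$b\le j$. The first paragraph gives $\E|Q_a|^2=0$. Thus all the $Q_a$
vanish, which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s5}

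Fix $\xi\in\mathcal G$. We evaluate the expectation of \eqref{PhiX} over
$g$ exactly. Since $|\tilde v^{\sf T}K_0v|\le2\|K_0\|\|g\|^2$ and $\|K_0\|$
is small, we may expand $\exp(-\tilde v^{\sf T}K_0v)$ and integrate
termwise. In $(\tilde v^{\sf T}K_0v)^d$ only the terms
$(-1)^{d-b}\|g\|^{2b}\mathfrak m$ contribute, where $\mathfrak m$ is a
monomial in $G',\overline{G'}$ of bidegree $(d-b,d-b)$. For $|s|<1$,
rescaling $g$ gives
\[
\E\big[e^{s\|g\|^2}\mathfrak m\,e^{-\langle K'G,G\rangle}\big]
=\frac{\E\mathfrak m}{(1-s)^{d-b}}\,\Theta(s),\qquad
\Theta(s)=\frac{(1-s)^{-n}}{\det(1+K'/(1-s))}\,.
\]
We extract the coefficient of $s^b$ by Cauchy's formula, and write the
resulting factor $b!$ as $\E|\zeta_0|^{2b}$. With
$\zeta=(\zeta_0,\dots,\zeta_{M-1})$ and
$\Lambda_s=\diag(s,s-1,\dots,s-1)$, this yields
\[
\E\big[(\tilde v^{\sf T}K_0v)^de^{-\langle K'G,G\rangle}\big]
=\frac1{2\pi i}\oint_{|s|=1/2}
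\E\langle K_0\Lambda_s^{-1}\zeta,\zeta\rangle^d\;\Theta(s)\,\frac{ds}s\,.
\]
Multiplying by $(-1)^d/d!$ and summing, we get
\[
\E\big(\Phi(X')\,\big|\,\xi\big)=\frac1{2\pi i}\oint_{|s|=1/2}
\frac{\Theta(s)\,ds}{s\det(1+K_0\Lambda_s^{-1})}\,.
\]
Since $\Lambda_s+K_0=K-(1-s)$, the denominator equals
\[
(s-1+\lambda_0)\prod_{j\ge1}\Big(1-\frac{\lambda_j}{1-s}\Big).
\]
Here $\lambda_0\ge1$ and $\lambda_0-1+\sum_{j\ge1}\lambda_j=\tr K_0=o(1)$.
So the only pole inside the contour is $s=1-\lambda_0$. Taking the residue,
we obtain $\E[\Phi(X');\mathcal G]=\sigma_nI(r)$.

Now $\sigma_{n_0}/\sigma_n\le3^{L(L+1)/2}$ and $M=L^3$. So \eqref{pnPhi}
and Lemma~\ref{lem4} give $p_n=I(r)+O(e^{-cM}/S)$. By Lemma~\ref{lem2},
\begin{equation}\label{final}
|p(r)-I(r)|\le Ce^{-cL}\big(I(r)+1/S\big).
\end{equation}
The next section shows, independently of this, that $I(r)\asymp1/S$.
Theorem~\ref{thm2} follows. \qed

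\section{Proof of Theorem \ref{thm1}}\label{s6}

By \eqref{final}, it suffices to prove the expansion for $I(r)$. In this
section constants may depend on $J$, and \emph{negligible} means smaller
than every power of $1/x$. Write
$I(r)=\E[1/(\mathcal D\mathcal N);\mathcal G]$, where
\[
\mathcal D=\prod_{j\ge1}(1-\lambda_j/\lambda_0),\qquad
\mathcal N=\sigma_n\lambda_0^n\det(1+K'/\lambda_0).
\]

By the Jacobi--Trudi formula, the $m\times m$ minor of $H$ with rows
$\alpha_i+m-i$ and columns $\beta_i+m-i$ is the skew Schur function
$s_{\alpha/\beta}$ with power sums $\xi_l$. If $k=n-m$, the product of the
weights that these rows carry in $K'$ is
\[
\prod_{i=1}^mw_{k-1+i-\alpha_i}
=\frac{\sigma_k}{\sigma_n}\prod_{\square\in\alpha}\frac x{k-c(\square)}\,.
\]
So the Cauchy--Binet formula gives
\begin{equation}\label{N}
\mathcal N=\sum_{k=n-M}^n\sigma_k\lambda_0^k\sum_{\beta\subset\alpha}
|s_{\alpha/\beta}|^2\prod_{\square\in\alpha}\frac x{k-c(\square)}\,,
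\end{equation}
where $\alpha$ has at most $n-k$ rows and $M-n+k$ columns. All the
fractions here are less than $0.4$. We compare the inner sum with the
partition function of Borodin's periodic Schur process (\cite{Bo};
\cite[I.5, Example~28]{Ma}):
\begin{equation}\label{Z}
Z(q)=\sum_{\beta\subset\alpha}q^{|\alpha|}|s_{\alpha/\beta}|^2
=\prod_{l\ge1}\frac1{1-q^l}
\exp\Big(\frac{q^l}{1-q^l}\cdot\frac{|\xi_l|^2}l\Big).
\end{equation}

On $\mathcal G$ we have $\mathcal D\ge\frac12$ and
$\mathcal N\ge\sigma_{n_0}\ge cS$. So $SI(r)$ changes negligibly if we
restrict to the event $\mathcal G_1$ that $|\xi_l|\le l\log x$ for all $l$.
On this event $|h_k|\le(2\log x)^k$. We have
$K=\sum_{k<M}k!\,x^{-k}H_k^*H_k$, where $H_k$ is the $k$-th row of $H$. The
terms with $k>J+1$ have total trace $O(x^{-J-2}\log^Cx)$. Perturbation
theory for a simple eigenvalue therefore gives expansions
\begin{equation}\label{pert}
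\begin{split}
\log\lambda_0&=\frac{|\xi_1|^2}x+
\frac{|\xi_1|^2+\frac12|\xi_2|^2+\re(\xi_1^2\bar\xi_2)}{x^2}+\dots,\\
\mathcal D&=1-\frac1x+\dots
\end{split}
\end{equation}
Their coefficients are polynomials in $\xi,\bar\xi$, and the remainder
after the term $x^{-j}$ is $O(x^{-j-1}\log^Cx)$. The displayed terms come
from $\lambda_0=1+|h_1|^2/x+(2|h_2|^2+|h_1|^2)/x^2+\dots$ and from
$\sum_{j\ge1}\lambda_j=\tr K-\lambda_0$.

On $\mathcal G_1$, both $\lambda_0^n$ and $Z(\frac12)$ are at most
$\exp(C\log^2x)$. By this and \eqref{sig}, the terms of \eqref{N} with
$|k-\nu|>\log^2x$ or $|\alpha|>\log^3x$ contribute negligibly to
$\mathcal N/S$. For the other terms the restrictions in \eqref{N} hold
automatically. Substituting $x=q\nu$, we get for these terms
\begin{equation}\label{W}
\lambda_0^k\prod_{\square\in\alpha}\frac x{k-c(\square)}
=e^{|\xi_1|^2/q}\,q^{|\alpha|}
\Big(\sum_{j<J}\frac{Y_j}{\nu^j}+O\Big(\frac{\log^Cx}{\nu^J}\Big)\Big),
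\end{equation}
where $Y_0=1$. Each $Y_j$ is a fixed polynomial in $1/q$, in $k-\nu$, in
finitely many $\xi_l,\bar\xi_l$, and in the sums
$\sum_{\square\in\alpha}c(\square)^i$, $0\le i\le j$. Its degree in $k-\nu$
is at most $j$.

Let $\langle\cdot\rangle$ denote the average over all $k\ge1$ with weights
$\sigma_k/S$ and, independently, over all pairs $\beta\subset\alpha$ with
weights $q^{|\alpha|}|s_{\alpha/\beta}|^2/Z(q)$. The discarded ranges
contribute negligibly to $\langle Y_j\rangle$ as well. Hence, on
$\mathcal G_1$,
\[
\mathcal N=S\,Z(q)\,e^{|\xi_1|^2/q}
\Big(\sum_{j<J}\frac{\langle Y_j\rangle}{\nu^j}
+O\Big(\frac{\log^Cx}{\nu^J}\Big)\Big).
\]
Each $\langle Y_j\rangle$ is a polynomial in $m_2,\dots,m_j$. Since
$\langle(2q)^{-|\alpha|}\rangle\le Z(\frac12)$, we have
$\langle|\alpha|^b\rangle\le C_b(1+\log Z(\frac12))^b$ for
$q\in[0.3,0.4]$. So the coefficients of this polynomial, and each of their
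derivatives in $q$, are bounded by constant multiples of powers of
$1+\log Z(\frac12)$. This random variable has all moments, and it is
$O(\log^2x)$ on $\mathcal G_1$.

Define $a_j$ by the identity of formal series
\begin{equation}\label{rule}
\sum_ja_j\nu^{-j}=\Big(\mathcal D\sum_j\langle Y_j\rangle\nu^{-j}\Big)^{-1},
\end{equation}
where $\mathcal D$ stands for its expansion \eqref{pert} with $x=q\nu$.
Then
\[
S\,I(r)=\E\bigg[\frac{e^{-|\xi_1|^2/q}}{Z(q)}
\sum_{j<J}\frac{a_j}{\nu^j}\bigg]+O\Big(\frac{\log^Cx}{\nu^J}\Big).
\]
By \eqref{Z}, the weight $e^{-|\xi_1|^2/q}/Z(q)$ has expectation
$q\prod_l(1-q^l)^2$. After normalization it defines a new expectation
$\tilde\E$, under which the $\xi_l$ are independent centred complex
Gaussian variables with
\[
\tilde\E|\xi_1|^2=q(1-q),\qquad\tilde\E|\xi_l|^2=l(1-q^l)\quad(l\ge2).
\]
This gives the expansion of Theorem~\ref{thm1} with $A_j=\tilde\E a_j$. The
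bounds above allow differentiation in $q$ under the expectation, so the
coefficients of $A_j$ are smooth. The logarithm in the remainder disappears
when we use $J+1$ in place of $J$.

It remains to find $A_1$. From \eqref{pert}, \eqref{W} and
$\langle k-\nu\rangle=0$,
\[
a_1=\frac1q-\frac{|\xi_1|^2+\frac12|\xi_2|^2+\re(\xi_1^2\bar\xi_2)}{q^2}
-\Big\langle\sum_{\square\in\alpha}c(\square)\Big\rangle .
\]
The substitution $\xi_l\mapsto(-1)^{l-1}\xi_l$ preserves $\tilde\E$ and
transposes the diagrams. It therefore changes the sign of the last term,
which must have mean zero. Thus
\[
A_1=\frac1q-\frac{q(1-q)+1-q^2}{q^2}=2-\frac1{q^2}\,,
\]
and Theorem~\ref{thm1} is proved. \qed

\begin{proof}[Proof of the Corollary]
We use the asymptotic series of the Barnes function,
\[
\log\prod_{j<k}j!=\frac{k^2}2\log k-\frac34k^2+\frac k2\log2\pi
-\frac1{12}\log k+\zeta'(-1)+\dots,
\]
which continues in powers of $k^{-2}$. For $|k-v|\le\log x$ it gives
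\[
\log\sigma_k=\frac{e^2}4x^2-\frac e2x\ell+\frac{\ell^2}8
+\frac1{12}\log(ex)-\zeta'(-1)-\frac{(k-v)^2}2+\dots
\]
Here the dots stand for an asymptotic series in positive powers of $1/x$,
whose coefficients are polynomials in $\ell$ and $k-v$. The other $k$
contribute negligibly. Summing over $k$, we get expansions in powers of
$1/x$ for $\log S$, $\nu-v$ and the $m_j$, and hence for $1/\nu$ and
$q-1/e$. Their coefficients are polynomial in $\ell$, and smooth and
$1$-periodic in $v$. Insert them into Theorem~\ref{thm1} and apply Taylor's
formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BA} Y.~Barhoumi-Andr\'eani, \emph{Extreme value statistics for the
roots of a complex Kac polynomial}, arXiv:1706.07516.

\bibitem{Bo} A.~Borodin, \emph{Periodic Schur process and cylindric
partitions}, Duke Math. J. \textbf{140} (2007).

\bibitem{BG} D.~Bump and A.~Gamburd, \emph{On the averages of
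characteristic polynomials from classical groups}, Comm. Math. Phys.
\textbf{265} (2006).

\bibitem{Ch} C.~Charlier, \emph{Large gap asymptotics on annuli in the
random normal matrix model}, Math. Ann. \textbf{388} (2024).

\bibitem{DS} P.~Diaconis and M.~Shahshahani, \emph{On the eigenvalues of
random matrices}, J. Appl. Probab. \textbf{31A} (1994).

\bibitem{Du} Y.-H.~Du, \emph{Hole phenomenon of Gaussian analytic functions
with power-exponential weights}, arXiv:2602.24193.

\bibitem{Fo} P.~J.~Forrester, \emph{Some statistical properties of the
eigenvalues of complex random matrices}, Phys. Lett. A \textbf{169} (1992).

\bibitem{GN} S.~Ghosh and A.~Nishry, \emph{Gaussian complex zeros on the
hole event: the emergence of a forbidden region}, Comm. Pure Appl. Math.
\textbf{72} (2019); arXiv:1609.00084.

\bibitem{JL} K.~Johansson and G.~Lambert, \emph{Multivariate normal
approximation for traces of random unitary matrices}, Ann. Probab.
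\textbf{49} (2021); arXiv:2002.01879.

\bibitem{Ma} I.~G.~Macdonald, \emph{Symmetric functions and Hall
polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{NS} M.~L.~Nazarov and E.~K.~Sklyanin, \emph{Sekiguchi--Debiard
operators at infinity}, Comm. Math. Phys. \textbf{324} (2013);
arXiv:1212.2781.

\bibitem{Ni} A.~Nishry, \emph{Asymptotics of the hole probability for zeros
of random entire functions}, Int. Math. Res. Not. (2010);
arXiv:0903.4970v2.

\bibitem{PV} Y.~Peres and B.~Vir\'ag, \emph{Zeros of the i.i.d.\ Gaussian
power series: a conformally invariant determinantal process}, Acta Math.
\textbf{194} (2005).

\bibitem{ST} M.~Sodin and B.~Tsirelson, \emph{Random complex zeroes, III.
Decay of the hole probability}, Israel J. Math. \textbf{147} (2005),
371--379.

\bibitem{ZZ} O.~Zeitouni and S.~Zelditch, \emph{Large deviations of
empirical measures of zeros of random polynomials}, Int. Math. Res. Not.
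(2010).

\bibitem{ZS} K.~\.Zyczkowski and H.-J.~Sommers, \emph{Truncations of random
unitary matrices}, J. Phys. A \textbf{33} (2000).

\end{thebibliography}

\end{document}
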